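\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\mA}{\mathcal A}\newcommand{\hA}{\hat{\mathcal A}}
\newcommand{\mL}{\mathcal L}\newcommand{\mD}{\mathcal D}
\newcommand{\mB}{\mathcal B}\newcommand{\mE}{\mathcal E}
\newcommand{\ho}{\hat\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\,\mathrm d}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diam}{diam}

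\title{Metastability of clustering KMS states\\ under extensive perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every exponentially clustering KMS state of a finite-range quantum spin system on $\Z^D$, $D\ge2$, survives any weak extensive perturbation as a metastable state. Only the unperturbed state is assumed to cluster. The temperature is arbitrary and phases may coexist. For a perturbation of strength $\eps$ and any $a<1/(D-1)$, local indistinguishability holds up to distance $\eps^{-a}$. Moreover, there is a nearby exponentially clustering state that satisfies the perturbed KMS condition up to an error $\exp(-c\eps^{-a})$. It is almost stationary for times $\exp(c\eps^{-a})$, both under the Hamiltonian dynamics and in contact with a heat bath, and it is described by response theory to all orders. The exponent $1/(D-1)$ is optimal in every dimension. The proof replaces Quantum Belief Propagation by a quasi-local unitary flow of the purified state.
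\end{abstract}

\section{Introduction}

We ask what decay of correlations in one thermal state implies about extensive perturbations of its Hamiltonian. Our answer is that the state always becomes metastable, with a lifetime that is stretched-exponential in the inverse strength of the perturbation. We also determine the best exponent valid for all models.

Fix a Hamiltonian $H$, a KMS state $\omega$ with exponential decay of correlations, and a short-range interaction $V$. Let $\omega_{\eps V_M}$ be the state obtained by switching on $\eps V$ in a finite region $M$. Becker \cite{B26}, extending work of Capel, Moscolari, Teufel and Wessel \cite{CMTW25}, proved that these states converge to a clustering KMS state for $H+\eps V$ if they satisfy local indistinguishability (LI). This means that enlarging $M$ far from an observable hardly changes its expectation. LI is a hypothesis on the perturbed system. So are the hypotheses of the general results connecting thermal states by local evolutions, which require clustering along a whole path of Hamiltonians \cite{MKS25,YK26}.

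For an exact statement, some such hypothesis is necessary. The plus phase of the low-temperature Ising model clusters exponentially, but in a small negative field no KMS state is close to it. Physically, the plus phase is still present as a metastable state. Theorem \ref{thm:main} shows that this is true for every exponentially clustering KMS state. For $a<1/(D-1)$ and $L\approx\eps^{-a}$ we construct a state $\omega^\eps$ with the following properties.
\begin{enumerate}
\item It is locally $O(\eps)$-close to $\omega$ and clusters exponentially, uniformly in $\eps$.
\item It agrees up to $\e^{-cL}$ with $\omega_{\eps V_M}$ in the bulk of a box $M$ of side $L$. Thus LI up to this scale follows from clustering of $\omega$ alone.
\item It satisfies the KMS condition for $H+\eps V$ up to $\e^{-cL}$, everywhere on the lattice.
\item It is almost stationary for times $\e^{cL}$.
\end{enumerate}
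Theorem \ref{thm:sharp} shows that the result is false for $a>1/(D-1)$, in every dimension.

Describing metastable phases by long-lived restricted equilibria goes back to Penrose and Lebowitz \cite{PL71}. Much finer results than ours are known for particular models, notably the planar Ising model \cite{SS98}. Where a low-temperature expansion converges, it yields metastable continuations \cite{Z84} or exact stability \cite{YLKR26}. Bergamaschi, Chen and Vazirani \cite{BCV25} derive structural properties of states that are assumed to be almost stationary under a heat bath. The closest analogues of our theorem concern pure states: Teufel's non-equilibrium almost-stationary states \cite{T20} and the metastable states of Yin, Surace and Lucas \cite{YSL24}. Both use a gap condition. We know of no earlier theorem at positive temperature that assumes only clustering, even for classical spins.

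Our proof works with the canonical purification of $\omega$. On this vector, Quantum Belief Propagation (QBP) \cite{H07,EO19,B26} is a quasi-local evolution in imaginary time. Motta et al.\ \cite{M20} observed that, by Uhlmann's theorem, such an evolution can be reproduced by local unitaries if all intermediate states cluster. Our main step, Theorem \ref{thm:unitary}, removes this assumption for weak evolutions. We solve a linear equation in the unperturbed state with almost no loss of locality, and we build the unitary flow by induction on the diameter of its terms. The induction uses a decreasing decay rate, as in prethermal normal forms \cite{ADHH17}.

We also need the purification to cluster. Li, Firanko and Hsieh \cite{LFH26} showed that this follows from clustering together with an approximate Markov property, and we prove the quantitative version that we need. The Markov property was recently established for finite systems by Nishikawa and Kuwahara \cite{NK26}, who report independent proofs by Kim and by Yang. We transfer it to arbitrary KMS states. Their result is stated for spins, so we treat spin systems and do not cover the fermionic setting of \cite{B26}. Unlike \cite{B26}, we also need the clustering bound to be polynomial in both supports.

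Section \ref{sec:setup} fixes the notation. Sections \ref{sec:qbp} and \ref{sec:stab} state the QBP and stability results, which are proved in Sections \ref{sec:pqbp} and \ref{sec:pstab}. The appendices contain the Markov property and the Lieb--Robinson estimates.

\section{Mathematical setup}\label{sec:setup}

\subsection{Spin systems and interactions}

Let $D\ge2$ and let $d$ be the maximum distance on $\Z^D$. We write $X_r=\{y:d(y,X)\le r\}$ and $B_r(x)=\{x\}_r$. Each site carries the algebra of $q\times q$ matrices. The quasi-local algebra is $\mA$, the algebra of a region $X$ is $\mA_X$, and $\E_X:\mA\to\mA_X$ is the normalized partial trace. An interaction $\Psi$ assigns a self-adjoint $\Psi(Z)\in\mA_Z$ to each finite set $Z$. We set
\[
\|\Psi\|_\lambda=\sup_x\sum_{Z\ni x}\e^{\lambda\diam Z}\|\Psi(Z)\|,\qquad \Psi_M=\sum_{Z\subseteq M}\Psi(Z),
\]
and we let $\Psi_x$ be the sum of the $\Psi(Z)$ whose lexicographically first site is $x$.

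Throughout, $\beta,\lambda>0$ are fixed, $H$ has finite range with $\|H\|_\lambda<\infty$, and $\|V\|_\lambda\le1$. The dynamics of $H+\eps V$ is $\tau^\eps$, and $\tau=\tau^0$. For $P=P^*\in\mA$, the dynamics of $H+P$ is $\tau^P$. We also fix
\[
0<a<\frac1{D-1},\qquad L=\lfloor\eps^{-a}\rfloor .
\]
Positive constants $C,c,p$ may change from line to line. They depend only on $D,q,\beta,\lambda,a$, the range and norm of $H$, and the constants in Definition \ref{def:cl}. An operator $N$ is \emph{localized at $x$} if $\|N\|\le C$ and $\|N-\E_{B_r(x)}N\|\le C\e^{-cr}$ for all $r\geq0$.

\subsection{KMS states and their purification}

A state $\omega$ is a $(\tau,\beta)$-KMS state if $\omega(B\tau_{\ii\beta}(A))=\omega(AB)$ for all $B$ and all entire $A$.

\begin{definition}\label{def:cl}
A state $\omega$ \emph{clusters exponentially} if there are $C_{\rm cor},n_{\rm cor},\mu_{\rm cor}>0$ such that
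\[
|\omega(AB)-\omega(A)\omega(B)|\le C_{\rm cor}(|X||Y|)^{n_{\rm cor}}\e^{-\mu_{\rm cor}d(X,Y)}\|A\|\|B\|
\]
for all finite $X,Y$ and all $A\in\mA_X$, $B\in\mA_Y$.
\end{definition}

From now on, $\omega$ is an exponentially clustering $(\tau,\beta)$-KMS state. We identify $\mA$ with its GNS representation on $\mathcal H$. The cyclic vector is $\Omega$, the modular operator is $\Delta$, and the modular conjugation is $J$. Put $\bar A=JAJ$, and let $\hA_X$ be the $C^*$-algebra generated by the commuting algebras $\mA_X$ and $J\mA_XJ$. These algebras form a spin system $\hA$ with local dimension $q^2$, for which we use the notation above. The \emph{purification} of $\omega$ is the state $\ho=\langle\Omega,\cdot\,\Omega\rangle$ on $\hA$.

For $P=P^*\in\mA$ let $\Omega_P=\e^{(\log\Delta-\beta P)/2}\Omega$. We use the following facts from Araki's perturbation theory, see \cite[Section 5.4.1]{BR} and \cite[Theorem 5.1]{DJP03}. After normalization, $\Omega_P$ defines a $(\tau^P,\beta)$-KMS state $\omega_P$, and $(\omega_P)_{P'}=\omega_{P+P'}$. The vector $\Omega_P$ is cyclic and separating, has modular conjugation $J$, and depends continuously on $P$. In particular,
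\begin{equation}\label{eq:ann}
\tau^P_{\ii\beta/2}(B)\,\Omega_P=\overline{B^*}\,\Omega_P\qquad\text{for all $\tau^P$-entire }B.
\end{equation}
Finally, $z\mapsto\Omega_{zP}$ is entire and $\|\Omega_{zP}-\Omega\|\le\e^{\beta|z|\|P\|/2}-1$.

\section{Quantum Belief Propagation for the purified state}\label{sec:qbp}

Let $f$ be the function with $\int f(t)\e^{\ii t\nu}\dd t=\tanh(\beta\nu/4)/(\beta\nu/4)$. This is the QBP kernel at inverse temperature $\beta/2$. It is even, non-negative and integrable, and it decays exponentially \cite[Section 3]{B26}. For a dynamics $\tau'$ and $P=P^*\in\mA$, define
\[
w(\tau',P)=\frac\beta4(\Phi+\bar\Phi)\in\hA,\qquad\Phi=\int f(t)\tau'_t(P)\dd t .
\]

\begin{proposition}[QBP equation for the purification]\label{prop:qbp}
For every $P=P^*\in\mA$,
\[
\frac{\mathrm d}{\mathrm ds}\Omega_{sP}=-w(\tau^{sP},P)\,\Omega_{sP}.
\]
\end{proposition}

\begin{proposition}[Clustering of the purification]\label{prop:pur}
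The algebra $\hA$ acts irreducibly on $\mathcal H$. For finite $X$, $r\ge0$, $O\in\hA_X$ and $O'\in\hA_{(X_r)^c}$,
\[
|\ho(OO')-\ho(O)\ho(O')|\le C|X|^p\e^{-cr}\|O\|\|O'\|.
\]
\end{proposition}

For the extensive perturbation $\eps V$, the formal QBP generator is $-\eps\sum_xW_x(s)$, where
\[
W_x(s)=w(\tau^{s\eps},V_x),\qquad s\in[0,1].
\]
By Lemma \ref{lem:filter}, $W_x(s)$ is localized at $x$. The next theorem reproduces this generator, term by term, with a unitary flow.

\begin{theorem}[Unitary QBP]\label{thm:unitary}
For all sufficiently small $\eps>0$ there are self-adjoint operators $K_x(s)\in\hA_{B_L(x)}$ localized at $x$ and real numbers $c_x(s)$ with $|c_x(s)|\le C$, both measurable in $s\in[0,1]$, with the following property. Let $\Lambda$ be finite and let $U_s$ solve
\begin{equation}\label{eq:U}
\dot U_s=\ii\eps\,U_s\sum_{y\in\Lambda}K_y(s),\qquad U_0=1 .
\end{equation}
Then, whenever $B_{2L}(x)\subseteq\Lambda$,
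\[
\bigl\|\bigl(\ii K_x(s)+U_s^*W_x(s)U_s-c_x(s)\bigr)\Omega\bigr\|\le C\e^{-cL}.
\]
\end{theorem}

Differential equations with measurable coefficients are understood in integrated form.

\section{Stability properties of clustering KMS states}\label{sec:stab}

To measure violations of the KMS condition, we use the entire elements
\[
A_{[z]}=\pi^{-1/2}\int\e^{-(t-z)^2}\tau^\eps_t(A)\dd t=\tau_z^\eps(A_{[0]}),\qquad z\in\mathbb C.
\]
Every $(\tau^\eps,\beta)$-KMS state $\varphi$ satisfies $\varphi(BA_{[\ii\beta]})=\varphi(A_{[0]}B)$.

We model a heat bath for $H+\eps V$ by the detailed-balance generators of \cite{DLL25} with a Gaussian filter, see also \cite{CKG23}. For a self-adjoint single-site operator $A$ with $\|A\|\le1$, set
\[
b=A_{[\ii\beta/4]},\qquad m=-\int\frac{\tau_t^\eps(A_{[0]}A_{[\ii\beta/2]})}{\beta\cosh(2\pi t/\beta)}\dd t,\qquad \mD_A(B)=b^*Bb+m^*B+Bm .
\]
Here $A_{[0]}A_{[\ii\beta/2]}=\tau^\eps_{\ii\beta/4}(b^*b)$, and the kernel has Fourier transform $1/(2\cosh(\beta\nu/4))$. Hence
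\begin{equation}\label{eq:db}
b^*b+m+m^*=0,\qquad\tau^\eps_{\ii\beta/2}(b^*)=b,\qquad\tau^\eps_{\ii\beta/2}(m^*)=m .
\end{equation}
A \emph{heat-bath semigroup} is $T_t=\exp(t\sum_{A\in\mathcal F}\mD_A)$, where $\mathcal F$ is a finite family of such operators, with at most $q^2$ per site. Our bounds are uniform in $\mathcal F$, so they also hold for infinite-volume limits.

\begin{theorem}[Clustering implies metastability]\label{thm:main}
There is $\eps_0>0$ such that for every $0<\eps\le\eps_0$ there is a state $\omega^\eps$ on $\mA$ with the following properties. Let $X$ be finite and $A\in\mA_X$ with $\|A\|\le1$.
\begin{enumerate}
\item \textbf{Closeness and decay of correlations.} We have $|\omega^\eps(A)-\omega(A)|\le C\eps|X|$. For all $r\geq0$ and $B\in\mA_{(X_r)^c}$,
\[
|\omega^\eps(AB)-\omega^\eps(A)\omega^\eps(B)|\le C|X|^p\e^{-cr}\|B\|.
\]
\item \textbf{Local indistinguishability.} If $0\le r\le L$ and $M\supseteq X_r$ is finite, then
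\[
|\omega^\eps(A)-\omega_{\eps V_M}(A)|\le C|X|^p\exp(C\eps|M|-cr).
\]
\item \textbf{Approximate KMS condition.} If $\diam X\le L$, then for all $B\in\mA$,
\[
|\omega^\eps(BA_{[\ii\beta]})-\omega^\eps(A_{[0]}B)|\le C\e^{-cL}\|B\|.
\]
\item \textbf{Lifetime.} If $T_t$ is $\tau^\eps_{t}$, $\tau^\eps_{-t}$ or a heat-bath semigroup, then for all $t\ge0$,
\[
|\omega^\eps(T_tA)-\omega^\eps(A)|\le C|X|^p(1+t)^p\e^{-cL}.
\]
\end{enumerate}
\end{theorem}

If $M$ has diameter $O(r)$, then $\eps|M|=O(\eps L^{D-1}r)$, and $\eps L^{D-1}\to0$ as $\eps\to0$. For such $M$, the bound in item 2 decays exponentially in $r$.

\begin{corollary}[Response theory to all orders]\label{cor:resp}
For $A\in\mA_X$ with $X$ finite, the limits
\[
\chi_k(A)=\lim_{\ell\to\infty}\frac1{k!}\frac{\mathrm d^k}{\mathrm dz^k}\omega_{zV_{X_\ell}}(A)\Big|_{z=0}
\]
exist, and $\omega^\eps(A)=\sum_{k=0}^N\chi_k(A)\eps^k+O(\eps^{N+1})$ for every $N$.
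\end{corollary}

\begin{remark}
Suppose that exponential LI in the sense of \cite{B26} holds for $\eps V$, uniformly in small $\eps$. By item 2, the KMS state constructed there then agrees with $\omega^\eps$ on each local observable up to an error exponentially small in $L$. Note also that item 4 concerns the evolution started in $\omega^\eps$. We make no claim about a sudden quench from $\omega$.
\end{remark}

\subsection{Optimality of the exponent}

Let $q=2$ and write $\sigma^1_x,\sigma^3_x$ for the Pauli matrices at $x$. A \emph{face} is the vertex set of a $(D-1)$-dimensional face of a unit cube of $\Z^D$. Consider
\begin{equation}\label{eq:model}
H(F)=-\prod_{x\in F}\sigma_x^3\quad\text{for faces }F,\qquad V(\{x\})=\sigma_x^3,
\end{equation}
with all other terms zero. For $D=2$ this is the Ising model. For $D=3$ it is the plaquette model, whose low-temperature order was proved in \cite{PW98}.

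\begin{theorem}[Optimality]\label{thm:sharp}
For large $\beta$, the interaction $H$ in \eqref{eq:model} has an exponentially clustering KMS state $\omega$ with $\omega(\sigma_x^3)\ge9/10$ for all $x$. There is $C_0$ such that the following holds for all small $\eps$ and $\ell=\lceil C_0\eps^{-1/(D-1)}\rceil$.
\begin{enumerate}
\item If $M$ is finite and contains a cube $Q$ of side $\ell$, then $\omega_{\eps V_M}(\sigma^3_x)<3/4$ for some $x\in Q$.
\item If a state $\varphi$ has $\varphi(\sigma_x^3)\ge3/4$ for all $x$, then $|\varphi(BA_{[\ii\beta]})-\varphi(A_{[0]}B)|\ge\e^{-C\ell}$ for some $A=\sigma^1_x$ and some $B$ with $\|B\|\le1$.
\item Let $\mathcal F=\{\sigma_x^1:x\in Q'\}$, where $Q'$ is any cube of side at least $\ell$. For every state $\varphi$ there are $x$ and $t\le\e^{C\ell}$ with $\varphi(T_t\sigma_x^3)<3/4$.
\end{enumerate}
In particular, Theorem \ref{thm:main} is false for every $a>1/(D-1)$.
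\end{theorem}

We leave the endpoint $a=1/(D-1)$ open.

\section{Proofs of the QBP results}\label{sec:pqbp}

\begin{proof}[Proof of Proposition \ref{prop:qbp}]
First let $P$ be entire, and let $\Delta_s$ be the modular operator of $\Omega_{sP}$. By \cite[Lemma 5.1]{B26}, the derivative equals $-\beta\int_0^{1/2}\Delta_s^uP\Omega_{sP}\dd u$. We insert $y=\log\Delta_s$ into
\[
\int_0^{1/2}\e^{uy}\dd u=\frac14(1+\e^{y/2})\frac{\tanh(y/4)}{y/4}
\]
and obtain $-\frac\beta4(1+\Delta_s^{1/2})\Phi\Omega_{sP}$. Since $\Phi$ is self-adjoint, $\Delta_s^{1/2}\Phi\Omega_{sP}=\bar\Phi\Omega_{sP}$. Both sides of the integrated equation are continuous in $P$, so it extends to all self-adjoint $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pur}]
Let $\rho_\Lambda$ be the density matrix of $\omega$ on a finite set $\Lambda$. It is invertible. The algebra $\hA_\Lambda$ acts on the Hilbert--Schmidt space of $\Lambda$ by $A\bar B:Y\mapsto AYB^*$. Let $\ho_\Lambda$ be the vector state of $\rho_\Lambda^{1/2}$.

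We claim that $\ho_\Lambda\to\ho$ on local operators. The vectors $Y\Omega$ with $Y\in\mA$ local form a core for $\Delta^{1/2}$. Hence the spectral theorem gives
\[
\ho(B^*\overline{B^*})=\langle B\Omega,\Delta^{1/2}B\Omega\rangle=\frac1\pi\int_0^\infty\inf_{Y\text{ local}}\bigl\{\omega(YY^*)+t\,\omega((B-Y)^*(B-Y))\bigr\}\frac{\mathrm dt}{t^{3/2}} .
\]
The same formula holds for $\ho_\Lambda$, with the infimum restricted to $Y\in\mA_\Lambda$. Dominated convergence and polarization prove the claim.

It suffices to treat contractions $O\in\hA_X$ and $O'\in\hA_{\Lambda\setminus X_{3r}}$, with $r\ge1$ and $\Lambda\supseteq X_{3r}$ large. Put $\sA=X$, $\sB_k=X_{kr}\setminus X_{(k-1)r}$, $\sB=\sB_1\sB_2\sB_3$ and $\sC=\Lambda\setminus X_{3r}$. Lemma \ref{lem:markov} and strong subadditivity give
\[
I(\sA:\sB_2\sB_3\sC|\sB_1)+I(\sB_1\sB_2:\sC|\sB_3)\le C|X_{2r}|\e^{-cr}.
\]
We apply Lemma \ref{lem:sqrt} to both terms, taking the adjoint in the second case. This yields
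\[
\|\rho_\Lambda^{1/2}-v_1v_3\rho_\sB^{1/2}\|_2\le C|X|^p\e^{-cr},
\]
where $v_1$ and $v_3$ denote left multiplication by $\rho_{\sA\sB_1}^{1/2}\rho_{\sB_1}^{-1/2}$ and by $\rho_{\sB_3\sC}^{1/2}\rho_{\sB_3}^{-1/2}$.

The map $v_1$ is an isometry. It acts only on the left copy of $\sB_1$, and it adjoins both copies of $\sA$. Therefore $v_1^*Ov_1$ is left multiplication by a contraction $o\in\mA_{\sB_1}$. Likewise, $v_3^*O'v_3$ is given by a contraction $o'\in\mA_{\sB_3}$. In the vector $v_1v_3\rho_\sB^{1/2}$, the operators $OO'$, $O$ and $O'$ thus have expectations $\omega(oo')$, $\omega(o)$ and $\omega(o')$. Since $d(\sB_1,\sB_3)\ge r$, the estimate follows from Definition \ref{def:cl} as $\Lambda\to\Z^D$.

Restricted to $\mA$, the estimate shows that $\omega$ is a factor state \cite[Theorem 2.6.10]{BR}. Hence $\hA'=\mA'\cap\mA''$ is trivial.
\end{proof}

To prove Theorem \ref{thm:unitary} we solve the equation $\ii K\Omega=A\Omega$ for self-adjoint $K$. The point of the first lemma is that $\|K\|$ is controlled by the norm of the vector $A\Omega$.

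\begin{lemma}\label{lem:step}
Let $S$ be finite, $r\ge0$ and $A\in\hA_S$ with $\ho(A)=0$. There is a self-adjoint $K\in\hA_{S_r}$ with $\ho(K)=0$ and
\[
\|K\|\le2\|A\Omega\|+\eta\|A\|,\qquad\|(A-\ii K)\Omega\|\le\eta\|A\|,\qquad\eta=\min(1,C|S|^p\e^{-cr}).
\]
\end{lemma}

\begin{proof}
If $\eta=1$ we take $K=0$. We may therefore assume that the bound $\delta=C|S|^p\e^{-cr}$ of Proposition \ref{prop:pur} is at most $1$. We also normalize $\|A\|=1$. Put
\[
\theta=\|A\Omega\|^2,\qquad\xi_1=A^*\Omega,\qquad\xi_2=(A^*A-\theta)\Omega .
\]
Write $\mathcal H=\mathcal H_1\otimes\mathcal H_2$ with $\hA_{S_r}=B(\mathcal H_1)$. Let $\rho,\sigma_1,\sigma_2$ be the reduced matrices of $\Omega,\xi_1,\xi_2$ on $\mathcal H_1$. By irreducibility and Kaplansky's theorem, Proposition \ref{prop:pur} holds for all $O'\in B(\mathcal H_2)$. Uhlmann's theorem then gives
\[
\tr(\rho^{1/2}\sigma_j\rho^{1/2})^{1/2}=\sup_{O'\in B(\mathcal H_2),\ \|O'\|\le1}|\langle\Omega,O'\xi_j\rangle|\le\delta .
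\]
Set $\sigma=\sigma_1+\sigma_2$. The trace of the square root is subadditive, so $\tr\rho^{1/2}\sigma^{1/2}\le2\delta$. Let $\Pi$ be the projection onto the positive part of $\rho-\sigma$. By the Powers--St{\o}rmer inequality,
\[
\tr\rho(1-\Pi)+\tr\sigma\Pi=\tfrac12\bigl(\tr\rho+\tr\sigma-\|\rho-\sigma\|_1\bigr)\le\tr\rho^{1/2}\sigma^{1/2}\le2\delta .
\]
Thus $(1-\Pi)\Omega$, $\Pi\xi_1$ and $\Pi\xi_2$ have norm at most $(2\delta)^{1/2}$, and consequently $\|(\Pi A^*A\Pi-\theta)\Omega\|\le C\delta^{1/2}$.

Let $\Pi'$ be the spectral projection of $\Pi A^*A\Pi$ for the interval $[0,\theta+\delta^{1/4}]$. Then $\|(1-\Pi')\Omega\|\le C\delta^{1/4}$. The operator $G=A\Pi\Pi'$ therefore satisfies
\[
\|G\|^2\le\theta+\delta^{1/4},\qquad\|(G-A)\Omega\|\le C\delta^{1/4},\qquad\|G^*\Omega\|\le C\delta^{1/2}.
\]
The expectation of $G-G^*$ is $O(\delta^{1/4})$. Taking $\ii K=G-G^*-\ho(G-G^*)$ proves the claim with $\eta=C\delta^{1/8}$.
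\end{proof}

For $x\in\Z^D$ and $n\ge1$, let $\mB_{x,n}$ be the real space of sums $A=\sum_SA_S$ with $A_S=A_S^*\in\hA_S$, where $x\in S$ and $\diam S\le n$. It is finite-dimensional. Let $\|A\|_{x,n}$ be the minimum of $\sum_S\|A_S\|$ over such representations.

\begin{lemma}\label{lem:solve}
For every $\vartheta>0$ there are $\mu>0$ and $C_\vartheta$ with the following property. For all $x$ and $n$ there are Borel maps $\mathsf S_j:\mB_{x,n}\to\mB_{x,n+j}$, $j\ge0$, such that
\[
(A-\ho(A))\Omega=\ii\sum_{j\ge0}\mathsf S_j(A)\Omega,\qquad\|\mathsf S_j(A)\|_{x,n+j}\le C_\vartheta\,n^\vartheta\e^{-\mu j}\|A\|_{x,n}.
\]
\end{lemma}

\begin{proof}
For existence it suffices to treat a single term $A\in\hA_S$ with $\|A\|\le1/2$. Put $A_0=A-\ho(A)$ and $r_k=2^k\lceil C_1\log(2n)\rceil$. Given $A_k\in\hA_{S_{r_k}}$, apply Lemma \ref{lem:step} with $r=r_k$ to obtain $K_k\in\hA_{S_{r_{k+1}}}$, and set $A_{k+1}=A_k-\ii K_k$. Since $|S_{r_k}|\le(n+1+2r_k)^D$, we can fix $C_1$ so large that the errors satisfy $\eta_k\le\e^{-c_1r_k}\le2^{-k-5}$ for some $c_1>0$. We have
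\[
\|A_{k+1}\Omega\|\le\eta_k\|A_k\|,\qquad\|K_k\|\le2\|A_k\Omega\|+\eta_k\|A_k\|.
\]
By induction, $\|A_k\|\le3+12\sum_j\eta_j\le4$. It follows that $A_0\Omega=\ii\sum_kK_k\Omega$, with $\|K_0\|\le3$ and $\|K_k\|\le12\e^{-c_1r_k/2}$ for $k\ge1$.

The set $S_{r_{k+1}}$ has diameter at most $n+4r_k$. Define $\mathsf S_{4r_k}(A)=K_k$, and $\mathsf S_j(A)=0$ for all other $j$. With $\mu=\min(c_1/8,\vartheta/(4C_1))$, the required bound is immediate for $k\ge1$. For $k=0$ it follows from $\e^{4\mu r_0}\le C_\vartheta n^\vartheta$.

Finally, for each $A\in\mB_{x,n}$ the sequences with the two stated properties form a nonempty compact set in the product topology. This set-valued map has a closed graph, so the Kuratowski--Ryll-Nardzewski theorem provides a Borel selection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
Choose $0<\vartheta\le1$ with $a(D-1+\vartheta)<1$, and take $\mu$ from Lemma \ref{lem:solve}. Telescoping the partial traces onto balls around $x$, we write $W_x=\sum_{n\ge1}W_{x,n}$ with
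\[
\|W_{x,n}(s)\|_{x,n}\le\tfrac12C_2\,n^{-2}\e^{-2\kappa n}
\]
for some $C_2$ and some $0<\kappa\le\mu/4$. For $1\le n\le L$ and $u,s\in[0,1]$, define recursively
\begin{align*}
Y_{x,n}(u,s)&=W_{x,n}(s)-\ii\eps\sum_{k=1}^{n-1}\sum_y\int_0^u[K_{y,k}(v),Y_{x,n-k}(v,s)]\dd v,\\
K_{x,n}(s)&=-\sum_{k=1}^n\mathsf S_{n-k}\bigl(Y_{x,k}(s,s)\bigr),
\end{align*}
where $\mathsf S_{n-k}$ is the map defined on $\mB_{x,k}$. We show by induction that these operators belong to $\mB_{x,n}$ and that
\begin{equation}\label{eq:ind}
\|Y_{x,n}(u,s)\|_{x,n}\le C_2\,n^{-2}\e^{-\kappa(2-u)n},\qquad\|K_{x,n}(u)\|_{x,n}\le C_3\,n^{\vartheta-2}\e^{-\kappa(2-u)n}.
\end{equation}
The first bound for all indices up to $n$ implies the second, with $C_3$ independent of $n$ and $\eps$. This follows from Lemma \ref{lem:solve} and $\sum_{k\le n}k^{-2}\e^{-\mu(n-k)/2}\le Cn^{-2}$.

For the first bound, consider a term of $Y_{x,n-k}$ with support $S$. It commutes with $K_{y,k}$ unless $y\in S_k$, and $|S_k|\le(2n)^D$. Moreover, two intersecting sets of diameters at most $n-k$ and $k$ have a union of diameter at most $n$. Hence the $\|\cdot\|_{x,n}$-norm of the integral term is at most
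\[
2\eps(2n)^DC_2C_3\,n^\vartheta\sum_{k=1}^{n-1}\frac1{k^2(n-k)^2}\int_0^u\e^{-\kappa(2-v)n}\dd v\le C\eps\,n^{D-1+\vartheta}\cdot C_2\,n^{-2}\e^{-\kappa(2-u)n}.
\]
The integral has gained one power of $n$. Since $\eps L^{D-1+\vartheta}\to0$, the factor $C\eps n^{D-1+\vartheta}$ is at most $1/2$ for small $\eps$. This proves \eqref{eq:ind}.

Set $K_x=\sum_{n\le L}K_{x,n}$, $Y_x=\sum_{n\le L}Y_{x,n}$ and $c_x(s)=\ho(Y_x(s,s))$. By \eqref{eq:ind}, $K_x$ is localized at $x$ and $c_x$ is bounded. Lemma \ref{lem:solve} gives
\[
\|(\ii K_x(s)+Y_x(s,s)-c_x(s))\Omega\|\le\sum_{k\le L}\sum_{j>L-k}\|\mathsf S_j(Y_{x,k}(s,s))\|\le C\e^{-\kappa L}.
\]
It remains to compare $Y_x(u,s)$ with $U_u^*W_x(s)U_u$. As a function of $u$, the latter solves $\dot Y=-\ii\eps\sum_{y\in\Lambda}[K_y(u),Y]$. The former solves the same equation, except for the commutators $[K_{y,k},Y_{x,n}]$ with $k+n>L$. Only $y\in B_{2L}(x)$ contribute, so the omitted terms have total norm at most $CL^{D+2}\e^{-\kappa L}$. The initial values differ by at most $C\e^{-\kappa L}$. Since the equation preserves norms, Duhamel's formula gives $\|Y_x(s,s)-U_s^*W_x(s)U_s\|\le C\e^{-cL}$.
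\end{proof}

\section{Proofs of the stability results}\label{sec:pstab}

We use the seminorms $[A]_X$ of Appendix \ref{app:lr}, which measure the exponential tails of $A$ outside $X$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U_s$ be given by \eqref{eq:U}. By Lemma \ref{lem:lr} and Duhamel's formula, $U_1^*AU_1$ converges as $\Lambda\to\Z^D$. We define
\[
\ho^\eps(A)=\lim_{\Lambda}\ho(U_1^*AU_1)\quad(A\in\hA),\qquad\omega^\eps=\ho^\eps|_{\mA}.
\]
We prove items 1 and 2 on the doubled algebra, uniformly in large $\Lambda$. There, $\omega_{\eps V_M}$ is replaced by the normalized vector state of $\Omega_{\eps V_M}$.

\subsubsection*{Closeness and decay of correlations}

Lemma \ref{lem:lr} gives $[U_s^*AU_s]_X\le C$. Hence the derivative of $U_s^*AU_s$ has norm at most $C\eps|X|$, which proves the first claim.

Let $B\in\hA_{(X_{3r})^c}$ be a contraction. By Lemma \ref{lem:lr} and \eqref{eq:osc}, the operators $U_1^*AU_1$ and $U_1^*BU_1$ are within $C|X|\e^{-cr}$ of contractions in $\hA_{X_r}$ and $\hA_{(X_{2r})^c}$, respectively. The second claim now follows from Proposition \ref{prop:pur}.

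\subsubsection*{Comparison with a finite patch}

After rescaling $r$, we may assume that $X_{4r}\subseteq M$. We also take $A=A^*$ and $\Lambda\supseteq M_{2L}$. Write $\mE$ for any quantity bounded by $C|X|^p\exp(C\eps|M|-cr)$, and set
\[
\psi_s=U_s\Omega,\qquad\phi_s=\Omega_{s\eps V_M},\qquad A'=A-\langle\psi_1,A\psi_1\rangle .
\]
We will write $A'=G+G^*$, where $G$ almost annihilates $\psi_1$, and then show that $G$ almost annihilates $\phi_1$ too.

Apply Lemma \ref{lem:step} to $\E_{X_r}(U_1^*AU_1)$ minus its expectation. This gives a self-adjoint $K'\in\hA_{X_{2r}}$ with $\|K'\|\le C$ and $\|(U_1^*A'U_1-\ii K')\Omega\|\le\mE$. By Lemma \ref{lem:lr}, the operator $G=\frac12(A'-\ii U_1K'U_1^*)$ satisfies
\[
G+G^*=A',\qquad\|G\psi_1\|\le\mE,\qquad\|G\|+[G]_{X_{2r}}\le C.
\]
Let $W(s)=\sum_{x\in X_{3r}}W_x(s)$, and solve $\dot G_s=-\eps[W(s),G_s]$ with $G_1=G$. Again by Lemma \ref{lem:lr},
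\begin{equation}\label{eq:G}
\|G_s\|+[G_s]_{X_{2r}}+[U_s^*G_sU_s]_{X_{2r}}\le C\e^{C\eps|M|}.
\end{equation}

Define $W^M_x$ like $W_x$, with $V$ restricted to subsets of $M$ both in the dynamics and in $V_x$. By Lemma \ref{lem:filter}, $W_x^M$ is localized at $x$, and $\|W_x^M-W_x\|\le C\e^{-cr}$ for $x\in X_{3r}$. Each of the vectors $\zeta=\psi$ and $\zeta=\phi$ solves an equation
\[
\dot\zeta_s=\eps\,(R_s-W(s))\,\zeta_s+e_s .
\]
For $\psi$, Theorem \ref{thm:unitary} gives this with
\[
R_s=\sum_{x\in X_{3r}}c_x(s)+\ii\sum_{x\in\Lambda\setminus X_{3r}}U_sK_x(s)U_s^*,\qquad\|e_s\|\le C|X_{3r}|\e^{-cL}.
\]
For $\phi$, Proposition \ref{prop:qbp} gives it with
\[
R_s=\sum_{x\in X_{3r}}(W_x(s)-W_x^M(s))-\sum_{x\in M\setminus X_{3r}}W^M_x(s),\qquad e_s=0 .
\]
In both cases the self-adjoint part of $R_s-W(s)$ has norm at most $C|M|$, and $\e^{-C\eps|M|}\le\|\zeta_s\|\le\e^{C\eps|M|}$. Moreover, \eqref{eq:G} and Lemma \ref{lem:lr}(1) give $\|[G_s,R_s]\|\le\mE$. Now
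\[
\frac{\mathrm d}{\mathrm ds}G_s\zeta_s=\eps(R_s-W(s))G_s\zeta_s+\eps[G_s,R_s]\zeta_s+G_se_s .
\]
Gr\"onwall's lemma therefore yields $\|G_s\zeta_s\|\le\e^{C\eps|M|}\|G_{s'}\zeta_{s'}\|+\mE$ for all $s,s'\in[0,1]$. Applied backwards to $\psi$, it gives $\|G_0\Omega\|\le\mE$. Applied forwards to $\phi$, it then gives $\|G\phi_1\|\le\mE$. Hence
\[
\frac{|\langle\phi_1,A'\phi_1\rangle|}{\|\phi_1\|^2}\le\frac{2\|G\phi_1\|}{\|\phi_1\|}\le\mE,
\]
which is item 2.

\subsubsection*{The KMS condition}

We work in the GNS representation of $\ho^\eps$, with cyclic vector $\Xi$, and write $\approx$ for equality up to $C\e^{-cL}$. Let $\diam X\le L$. We claim that
\begin{equation}\label{eq:almost}
A_{[z+\ii\beta/2]}\,\Xi\approx\overline{(A_{[z]})^*}\,\Xi,\qquad|z|\le\beta .
\end{equation}
Let $G$ be the difference of these two operators. Put $M=X_{2L}$, and define $G^M$ in the same way, using the dynamics of $H+\eps V_M$. By \eqref{eq:ann}, $G^M\Omega_{\eps V_M}=0$. By Lemma \ref{lem:filter}, there is $G'\in\hA_{X_L}$ with $G\approx G'\approx G^M$. Since $\eps|M|\le C\eps L^D=o(L)$, item 2 applied to $G'^*G'$ with $r=L$ proves \eqref{eq:almost}.

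We use \eqref{eq:almost} first for $A$ with $z=\ii\beta/2$, and then for $A^*$ with $z=-\ii\beta/2$. For every contraction $B\in\mA$ this gives
\[
\langle\Xi,BA_{[\ii\beta]}\Xi\rangle\approx\langle\Xi,B\,\overline{(A_{[\ii\beta/2]})^*}\,\Xi\rangle=\langle\overline{A_{[\ii\beta/2]}}\,\Xi,B\Xi\rangle\approx\langle(A_{[0]})^*\Xi,B\Xi\rangle .
\]
This is item 3.

\subsubsection*{The heat-bath dynamics}

Consider a generator $\mD$ attached to the site $x$. Its coefficients $b$ and $m$ are localized at $x$ by Lemma \ref{lem:filter}. In view of \eqref{eq:ann} and \eqref{eq:db}, the proof of \eqref{eq:almost} also gives $b\Xi\approx\bar b\Xi$ and $m\Xi\approx\bar m\Xi$. For every contraction $B\in\mA$ we obtain
\[
\omega^\eps(\mD B)\approx\langle\Xi,B\,\overline{(b^*b+m^*+m)}\,\Xi\rangle=0 .
\]
Together with Lemma \ref{lem:lr}, this shows $|\omega^\eps(\mD T_tA)|\le C\min(\e^{-cL},\e^{Ct-c\,d(x,X)})$. The sum over all generators is at most $C|X|(1+t)^D\e^{-cL/2}$. Integration in $t$ proves item 4 for the heat bath.

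\subsubsection*{The Hamiltonian dynamics}

Let $\Psi=H+\eps V$, and let $\mL$ be the closure of $\sum_Z[\Psi(Z),\cdot\,]$. From here on, $\approx$ allows an error $C|X|^p\e^{-cL}$. We first prove that $\omega^\eps(\mL A)\approx0$, for $X$ of any diameter.

Put $M=X_{3L}$ and $h=\Psi_M$, so that $\mL A\approx[h,A]$. Apply item 3 to the terms of $h$ with diameter at most $L$, and bound the other terms by their norms. We get
\begin{equation}\label{eq:h}
\omega^\eps(h_{[0]}A)\approx\omega^\eps(Ah_{[\ii\beta]}),\qquad\omega^\eps(h_{[0]})\approx\omega^\eps(h_{[\ii\beta]}).
\end{equation}
Because $[h,h]=0$, we have $\mL h=\sum_{Z\not\subseteq M}[\Psi(Z),h]$. Hence $\|\mL h\|\le C|M|$ and $[\mL h]_{M^c}\le C$. For $z\in\{0,\ii\beta\}$ consider
\[
g_z=h_{[z]}-h=\pi^{-1/2}\int\e^{-(t-z)^2}\int_0^t\tau_u^\eps(\ii\mL h)\dd u\dd t .
\]
Lemma \ref{lem:lr} gives $\|g_z\|\le C|M|$ and $[g_z]_{M^c}\le C$, so $g_z\approx\E_{(X_L)^c}g_z$. Using \eqref{eq:h} and the clustering in item 1, we conclude that
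\[
\omega^\eps([h,A])\approx\omega^\eps(Ag_{\ii\beta})-\omega^\eps(g_0A)\approx\omega^\eps(A)\,\omega^\eps(g_{\ii\beta}-g_0)\approx0 .
\]

Finally, write $\tau_t^\eps(A)=\sum_{k\ge0}A_k$ by telescoping the maps $\E_{X_k}$. Then $A_k\in\mA_{X_k}$ and $\|A_k\|\le\min(2,C|X|\e^{C|t|-ck})$. Since $\mL$ is closed,
\[
|\omega^\eps(\mL\tau_t^\eps A)|\le C\e^{-cL}\sum_k|X_k|^p\|A_k\| .
\]
The sum is bounded by a polynomial in $|X|$ and $|t|$. Integration in $t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:resp}]
Here constants may depend on $A$ and $X$. By the last fact in Section \ref{sec:setup}, the function $F_\ell(z)=\omega_{zV_{X_\ell}}(A)$ extends analytically to a disc of radius $\varrho_\ell=c\ell^{-D}$, where it is bounded uniformly in $\ell$.

For large $\ell$, item 2 of Theorem \ref{thm:main} with the exponent $1/D$ gives $|F_{\ell+1}-F_\ell|\le C\e^{-c\ell}$ on $[0,\varrho_{\ell+1}]$. By the two-constants theorem in the slit disc, the same bound holds for $|z|\le\varrho_{\ell+1}/2$, with a smaller $c$. The $k$-th Taylor coefficients of $F_{\ell+1}$ and $F_\ell$ thus differ by at most $C(C\ell^D)^k\e^{-c\ell}$. Hence they converge, with an error exponentially small in $\ell$.

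Now take $\ell=\lceil\log^2\eps\rceil$. By item 2, $\omega^\eps(A)-F_\ell(\eps)$ is smaller than any power of $\eps$. So is the error in each Taylor coefficient. The Taylor remainder of $F_\ell$ after order $N+1$ is $O((\eps\ell^D)^{N+2})=O(\eps^{N+1})$, which proves the expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We first construct $\omega$, and then estimate the cost of reversing all spins in a cube.

\subsubsection*{The plus phase}

Encode a finite set of minus spins as a Laurent polynomial $u\in\mathbb F_2[t_1^{\pm1},\dots,t_D^{\pm1}]$. The violated faces perpendicular to direction $i$ are then given by $s_i=u\prod_{j\ne i}(1+t_j)$. The elements $1+t_j$ are distinct primes of this factorial ring. Hence a family $(s_i)$ comes from some $u$ exactly when $(1+t_i)s_i$ is independent of $i$. Each coefficient of this condition involves only the faces of one unit cube.

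Call two faces adjacent if they lie in a common unit cube, and call the components of the violated set contours. Each contour $\Gamma$ satisfies the condition by itself, so it comes from a unique $u_\Gamma$, and $u=\sum u_\Gamma$. Comparing degrees in each variable shows two things. First, $u_\Gamma$ lies in the bounding box of $\Gamma$. Second, $u$ lies in a given box exactly when every $u_\Gamma$ does. The Gibbs measure in a box with plus boundary condition is therefore a hard-core gas of contours with weights $\e^{-2\beta|\Gamma|}$.

At most $C^n$ connected sets of $n$ faces have a bounding box containing a given site, where $C$ depends only on $D$. The Peierls argument thus gives magnetization at least $9/10$ for large $\beta$.

For clustering, take two independent samples, and call the components of the union of their violated sets clusters. Exchanging the samples on a union of clusters preserves the product measure. Let $f$ and $g$ be functions of the spins in $X$ and $Y$, and let $f'$ and $g'$ be their values in the second sample. Their covariance is half the expectation of $(f-f')(g-g')$. Suppose that no cluster has a bounding box meeting both $X$ and $Y$. Then exchanging all clusters whose box meets $X$ reverses the sign of this product, so this event contributes zero. A given set of $n$ faces is a cluster with probability at most $3^n\e^{-2\beta n}$. For large $\beta$, the covariance is therefore at most $C|X|\e^{-d(X,Y)}\|f\|\|g\|$.

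Extend these measures to $\mA$ through the diagonal part of an observable. Any thermodynamic limit is a KMS state $\omega$ with the required properties.

\subsubsection*{Reversing a cube}

Let $E_x$ be the change of $H+\eps V$ caused by reversing the spin at $x$. For a function $f$ of the spins, let $f^x$ be its composition with this reversal. Given a cube $Q$ of side $\ell$, a site $x\in Q$ and a state $\varphi$, set
\[
\delta_x=\sup\bigl\{|\varphi(f\e^{-\beta E_x})-\varphi(f^x)|:\ |f|\le1,\ f\text{ depends on the spins in }Q_1\bigr\}.
\]
We claim that
\begin{equation}\label{eq:defect}
\varphi(\sigma_x^3)\ge3/4\text{ for all }x\in Q\quad\Longrightarrow\quad\sum_{x\in Q}\delta_x\ge\e^{-C\ell}.
\end{equation}
List $Q$ lexicographically as $x_1,\dots,x_N$. Let $\theta_k$ reverse the first $k$ spins, and let $E^{(k)}$ be the resulting change of energy. The first $k$ sites form a disjoint union of at most $D$ boxes with sides at most $\ell$. A face meets a box in an odd number of sites only if it straddles the boundary in each of its $D-1$ directions. For each box, at most $D2^{D-1}\ell$ faces do so. Thus the contribution of $H$ to $E^{(k)}$ is at most $C_4\ell$ in absolute value, in every configuration. Choose $C_0$ with $C_0^{D-1}\ge C_4+1$. Then $|E^{(k)}|\le C\ell$.

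Let $\mathbf 1_+$ be the indicator of the event that the mean spin in $Q$ is at least $1/2$. Markov's inequality gives $\varphi(\mathbf 1_+)\ge1/2$. On this event, $E^{(N)}\le C_4\ell-\eps\ell^D\le-\ell$. The functions
\[
f_k=\bigl(\mathbf 1_+\e^{-\beta(E^{(N)}-E^{(k)})}\bigr)\circ\theta_k
\]
satisfy $f_{k-1}=f_k^{x_k}\e^{-\beta E_{x_k}}$ and $|f_k|\le\e^{C\ell}$. Telescoping gives
\[
\tfrac12\e^{\beta\ell}\le\varphi(f_0)\le\varphi(f_N)+\e^{C\ell}\sum_{x\in Q}\delta_x\le1+\e^{C\ell}\sum_{x\in Q}\delta_x,
\]
which proves \eqref{eq:defect}.

For $A=\sigma_x^1$ we have $A_{[z]}=A\exp(\ii zE_x-E_x^2/4)$. With $B=f\e^{E_x^2/4}A$, this gives $BA_{[\ii\beta]}=f\e^{-\beta E_x}$ and $A_{[0]}B=f^x$. Item 2 now follows from \eqref{eq:defect}. The same computation shows that $\omega_{\eps V_M}$ has $\delta_x=0$ for all $x\in Q\subseteq M$, which gives item 1.

On diagonal observables, $T_t$ is the Glauber dynamics in $Q'$ with rates $\exp(-\beta E_x/2-E_x^2/2)$. These rates are bounded above and below. They are reversible for the Gibbs measure of $H+\eps V$ on $Q'_1$. Let $S(t)$ be the relative entropy of the evolved spin distribution on $Q_1'$ with respect to this measure, so that $0\le S(t)\le C|Q'|$. Write $j$ and $j'$ for the probability fluxes of a reversal and of its inverse. We sum over sites and configurations, and use $(j-j')\log(j/j')\ge(j-j')^2/(j+j')$ and the Cauchy--Schwarz inequality. For any family of disjoint cubes $Q\subseteq Q'$ of side $\ell$, this gives
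\[
-\dot S(t)=\frac12\sum(j-j')\log\frac j{j'}\ge c\sum_Q\sum_{x\in Q}\delta_x(t)^2 .
\]
The family can be chosen with at least $|Q'|/(2\ell)^D$ members. Hence, for any $t_0>0$, some cube has $\sum_{x\in Q}\delta_x(t)^2\le C\ell^D/t_0$ at some time $t\le t_0$. Taking $t_0=\e^{C'\ell}$ with $C'$ large and using \eqref{eq:defect} proves item 3.
\end{proof}

\appendix

\section{Technical lemmas}

For disjoint finite sets we write $I(\sA:\sC|\sB)=S(\sA\sB)+S(\sB\sC)-S(\sB)-S(\sA\sB\sC)$, where $S$ is the von Neumann entropy. For an operator $O$ on $\sA\sB\sC$, let $\nu(O)$ be the infimum of $\sum_j\|O_j\|\|O_j'\|$ over all representations $O=\sum_jO_jO_j'$ with $O_j\in\mA_{\sA\sB}$ and $O'_j\in\mA_{\sB\sC}$. We quote the two estimates from which \cite[Theorem 1]{NK26} is obtained. The first is Equation (10) of that paper. The second is the result of inserting its Equations (13) and (14) into (10).

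\begin{theorem}[Nishikawa--Kuwahara]\label{thm:nk}
Let $h=\sum_Zh_Z$ be a Hamiltonian on a finite spin system $\sA\sqcup\sB\sqcup\sC$, with no term meeting both $\sA$ and $\sC$. Its Gibbs state satisfies
\[
I(\sA:\sC|\sB)\le\mathcal N(h):=\int\frac{\pi\log\nu(\e^{-\ii t\beta h})}{4\sinh^2(\pi t/2)}\dd t .
\]
If every term acts on at most $k$ sites and $\sum_{Z\ni x}\|h_Z\|\le g$ for all $x$, then $\mathcal N(h)\le C|\sA|\e^{-cR}$. Here $R$ is the distance between $\sA$ and $\sC$ in the interaction graph, and $C,c$ depend only on $\beta,g,k,q$.
\end{theorem}

\begin{lemma}\label{lem:markov}
Every $(\tau,\beta)$-KMS state $\omega$ satisfies $I(\sA:\sC|\sB)\le C|\sA|\e^{-cr}$ for finite $\sA$, $\sB=\sA_r\setminus\sA$ and finite $\sC\subseteq(\sA_r)^c$.
\end{lemma}

\begin{proof}
Since $I\le2|\sA|\log q$, we may assume that $r$ exceeds the range of $H$. Take a large cube $\Lambda\supseteq\sA\sB$. Let $P$ be the sum of the terms of $H$ meeting $\Lambda$, and put $\tilde\omega=\omega_{-P}$. The dynamics $\tau^{-P}$ fixes $\mA_\Lambda$. By the KMS condition, $\tilde\omega$ is therefore invariant under the unitaries of $\mA_\Lambda$. Its density matrices on larger cubes $\Lambda_n\uparrow\Z^D$ thus have the form $\e^{-\beta h_n}$ with $h_n\in\mA_{\Lambda_n\setminus\Lambda}$.

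The Gibbs states of $h=P+h_n$ converge weakly to $\omega$. Indeed, they minimize the functional $\varphi\mapsto S(\varphi\|\tilde\omega)+\beta\varphi(P)$ on $\mA_{\Lambda_n}$, where $S(\cdot\|\cdot)$ is the relative entropy. On $\mA$, this functional is the increasing limit of its finite-volume versions, and its unique minimizer is $\tilde\omega_P=\omega$ \cite[Chapters 5 and 12]{OP93}. Any weak limit point of the finite-volume minimizers is then a minimizer, so it equals $\omega$.

We bound $\mathcal N(h)$ for the partition of $\Lambda_n$ into $\sA$, $\sB$ and the rest. Let $h'=H_\Lambda+h_n$, and let $h_\sA$ be the sum of the terms meeting $\sA$. Define $\Theta(t)=\e^{-\ii th}\e^{\ii t(h-h_\sA)}$, and define $\Theta'(t)$ likewise with $h'$. Right multiplication by a unitary supported outside $\sA$ preserves $\nu$. Hence
\[
\nu(\e^{-\ii th})=\nu(\Theta(t)),\qquad\nu(\Theta'(t))\le\nu(\e^{-\ii tH_\Lambda}).
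\]
The generator of $\Theta$ is the evolution of $h_\sA$ under $h-h_\sA$. The generator of $\Theta'$ is the evolution of $h_\sA$ under $H_\Lambda-h_\sA$. The difference $h-h'$ consists of the terms crossing the boundary of $\Lambda$. Lemma \ref{lem:lr} and two applications of Duhamel's formula give
\[
\|\Theta(t)-\Theta'(t)\|\le\min(2,\delta_\Lambda t^2\e^{C|t|}),
\]
where $\delta_\Lambda$ is independent of $n$ and tends to zero as $\Lambda\to\Z^D$ with $\sA$ fixed.

Expanding in matrix units on $\sA$ shows that $\nu(O)\le q^{2|\sA|}\|O\|$. Since $\nu\ge1$ on unitaries, dominated convergence yields $\mathcal N(h)\le\mathcal N(H_\Lambda)+o(1)$ as $\Lambda\to\Z^D$, uniformly in $n$. Apply the first part of Theorem \ref{thm:nk} to $h$ and the second part to $H_\Lambda$. By strong subadditivity, the bound persists when the third region is reduced to $\sC$. Now let $n\to\infty$, and then $\Lambda\to\Z^D$.
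\end{proof}

The next lemma uses the interpolation method of \cite{JRSWW18}. The function $F$ in its proof also appears in \cite{NK26}.

\begin{lemma}\label{lem:sqrt}
Let $\rho$ be an invertible density matrix on $\sA\sB\sC$, and let $d_\sA$ be the dimension of $\sA$. Then, with an absolute constant $C$,
\[
\|\rho^{1/2}-\rho_{\sA\sB}^{1/2}\rho_\sB^{-1/2}\rho_{\sB\sC}^{1/2}\|_2^3\le C(1+\log d_\sA)\,I(\sA:\sC|\sB).
\]
\end{lemma}

\begin{proof}
The function $F(z)=\tr(\rho_{\sA\sB}^z\rho_\sB^{-z}\rho_{\sB\sC}^z\rho^{1-z})$ is bounded and analytic for $0\le\operatorname{Re}z\le1/2$. It satisfies $F(0)=1$, $F'(0)=-I$ and $|F(\ii t)|\le1$. Moreover $F(\frac12+\ii t)=\tr\xi_t^*\zeta_t$, where
\[
\xi_t=\rho^{1/2+\ii t}\rho_{\sB\sC}^{-\ii t},\qquad\zeta_t=\rho_{\sA\sB}^{1/2+\ii t}\rho_\sB^{-\ii t}\,\rho_\sB^{-1/2}\rho_{\sB\sC}^{1/2}.
\]
Right multiplication by $\rho_\sB^{-1/2}\rho_{\sB\sC}^{1/2}$ is a Hilbert--Schmidt isometry from $\sA\sB$ to $\sA\sB\sC$, so both are unit vectors. Thus $\operatorname{Re}(1-F)$ is a non-negative harmonic function on the strip. On the right edge it equals $e(t)^2/2$, where $e(t)=\|\xi_t-\zeta_t\|_2$. Poisson's formula gives
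\[
\operatorname{Re}(1-F(x))\ge\int\frac{\sin2\pi x}{\cosh2\pi t+\cos2\pi x}\,\frac{e(t)^2}2\dd t .
\]
Dividing by $x$ and letting $x\downarrow0$, we find $\int_{-1}^1e(t)^2\dd t\le CI$.

We have $\xi_t=\mathcal R^{\ii t}\rho^{1/2}$ for the positive operator $\mathcal RY=\rho Y\rho_{\sB\sC}^{-1}$. In the vector $\rho^{1/2}$, the expectation of $\mathcal R^{-1}$ is $d_\sA$. The expectation of $\mathcal R$ is $\tr\rho^2\rho_{\sB\sC}^{-1}\le d_\sA$, because $\rho\le d_\sA\rho_{\sB\sC}$. It follows that $\|\dot\xi_t\|_2=\|(\log\mathcal R)\rho^{1/2}\|_2\le C(1+\log d_\sA)$. The same argument, combined with the isometry, applies to $\zeta_t$. Hence $e$ is Lipschitz with some constant $1\le k\le C(1+\log d_\sA)$. Since $e(0)\le2$, this implies $\int_{-1}^1e(t)^2\dd t\ge e(0)^3/(4k)$.
\end{proof}

\section{Locality estimates}\label{app:lr}

This appendix applies to both $\mA$ and $\hA$. Put $u_y(A)=\|A-\E_{\{y\}^c}A\|$. Removing one site at a time gives
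\begin{equation}\label{eq:osc}
\|A-\E_MA\|\le\sum_{y\notin M}u_y(A),\qquad\|[N,A]\|\le2\|N\|\sum_{z\in Z}u_z(A)\quad(N\in\mA_Z).
\end{equation}
For any nonempty $X\subseteq\Z^D$ define
\[
[A]_X=\sup_y\e^{\gamma d(y,X)}u_y(A).
\]
The next lemma holds for all sufficiently small $\gamma>0$. We fix one value that suits all the families of localized operators used in the paper.

\begin{lemma}\label{lem:lr}
Let $N_x(t)$ be self-adjoint and localized at $x$, and let $N(t)=\sum_{x\in\Lambda}N_x(t)$ with $\Lambda$ finite and nonempty.
\begin{enumerate}
\item We have $\|[N_x(t),A]\|\le C\e^{-c\,d(x,X)}[A]_X$. The same bound holds for $\|\mD A\|$ if $\mD$ is a heat-bath generator attached to $x$.
\item If $\dot A=\ii[N(t),A]$, then $[A(t)]_X\le\e^{C|t-t'|}[A(t')]_X$. The same holds for $A(t)=\tau_t^\eps(A)$, and for heat-bath semigroups when $t\ge t'$.
\item If $\dot A=\eps[N(t),A]$, then $\|A(t)\|$ and $[A(t)]_X$ change by at most a factor $\e^{C\eps|\Lambda||t-t'|}$ between the times $t'$ and $t$.
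\end{enumerate}
\end{lemma}

\begin{proof}
An operator $O$ localized at $x$ is a sum of terms supported in the balls $B_n(x)$, with norms at most $C\e^{-cn}$. Only the terms with $n\ge d(x,y)$ contribute to $O-\E_{\{y\}^c}O$. Hence $u_y(O)\le C\e^{-c\,d(x,y)}$, and \eqref{eq:osc} gives
\begin{gather*}
\|[O,A]\|\le C\sum_z\e^{-c\,d(x,z)}u_z(A),\\
\|[O-\E_{\{y\}^c}O,A]\|\le C\sum_z\e^{-c\,d(x,y)-c\,d(x,z)}u_z(A).
\end{gather*}
This proves item 1, because $2\mD A=b^*[A,b]+[b^*,A]b+[A,m-m^*]$.

Let $\mathcal G$ be one of the finite-volume generators in item 2, with $\mD$ written in the form just given. Let $\mathcal G^y$ be obtained from $\mathcal G$ by applying $\E_{\{y\}^c}$ to every $N_x$, $b$ and $m-m^*$. Then $\mathcal G^y$ commutes with $\E_{\{y\}^c}$ and generates contractions. Summing the estimates above over $x$ gives
\[
\|(\mathcal G-\mathcal G^y)A\|\le C\sum_z\e^{-c\,d(y,z)}u_z(A).
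\]
Duhamel's formula for $A-\E_{\{y\}^c}A$ therefore yields
\[
u_y(A(t))\le u_y(A(t'))+C\int_{t'}^t\sum_z\e^{-c\,d(y,z)}u_z(A(v))\dd v .
\]
Iterating this inequality proves item 2 for $\gamma<c$. For unitary evolutions, time can be reversed, and the bound passes to the infinite-volume limit. In item 3, the kernel gains a factor $\eps$, and both $\mathcal G$ and $\mathcal G^y$ have norm at most $C\eps|\Lambda|$. The same iteration then applies.
\end{proof}

\begin{lemma}\label{lem:filter}
Let $\tau'$ and $\tau''$ be the dynamics of two interactions with $\|\cdot\|_\lambda\le C$ that agree on all subsets of $X_r$. Let $g$ be a function with $\int|g(t)|\e^{c|t|}\dd t\le C$. For $A\in\mA_X$ put $A'=\int g(t)\tau_t'(A)\dd t$, and define $A''$ likewise. Then
\[
\|A'-\E_{X_r}A'\|+\|A'-A''\|\le C|X|\e^{-cr}\|A\|.
\]
If $A$ is instead localized at $x$ and $X=\{x\}$, the left-hand side is at most $C\e^{-cr}$.
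\end{lemma}

\begin{proof}
Let $\|A\|\le1$. The difference of the two interactions is a sum of operators $N_x$ localized at $x$, with $\|N_x\|\le C\e^{-cr}$ for $x\in X_{r/2}$. By Lemma \ref{lem:lr}, \eqref{eq:osc} and Duhamel's formula, both $\|\tau_t'A-\E_{X_r}\tau_t'A\|$ and $\|\tau'_tA-\tau''_tA\|$ are at most $C|X|\e^{C|t|-cr}$. We use this bound when $|t|$ is less than a small multiple of $r$, and the bound $2$ otherwise. For a localized operator, first replace $A$ by $\E_{B_{r/2}(x)}A$.
\end{proof}

\end{document}
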